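\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newenvironment{pf}[1]{\def\pfnum{\ref{#1}}\medbreak{\it Proof of \pfnum:}}%
{\par\nopagebreak\smallskip\noindent\hfill\fbox{\pfnum}\medbreak}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Sph}{{\bf S}}
\newcommand{\Diff}{\mathit{Diff}}
\newcommand{\Zoll}{\mathit{Zoll}}
\newcommand{\Round}{\mathit{Round}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Q}{{\cal Q}}

\begin{document}

\title{Geodesic fiberings and the space of\\ Zoll Finsler metrics on the
2-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\footnotesize 2020 Mathematics Subject Classification\ \
Primary: 53C22, 58D17\ \ Secondary: 53C60, 53E10, 57R35}

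\section{Introduction}
\label{intro}

Let $M$ be the smooth 2-sphere. A Finsler metric on $M$ is called {\it
Zoll} when every one of its geodesics is a simple closed curve of length
$2\pi$. Denote the space of these metrics by $\Zoll(M)$. It contains the
space $\Round(M)$ of Riemannian metrics of curvature~1, and much else.
O.~Zoll \cite{Zoll} found examples among the surfaces of revolution, and
V.~Guillemin \cite{Guillemin} showed that every odd function is tangent to
a conformal deformation of the standard metric through Riemannian Zoll
metrics. C.~LeBrun and L.~Mason \cite{LM1,LM2} described such metrics by
twistor methods. Finsler examples are more plentiful still, since the
standard unit cotangent bundle can be moved by any homogeneous
symplectomorphism near the identity.

Little is known about the global shape of these spaces. It is an old
question whether every Zoll metric can be joined to a round one by a path
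of Zoll metrics (see \cite{Berger,Besse,Sabourau}). In the Finsler setting,
S.~Sabourau \cite{Sabourau} proved that the answer is yes for reversible
metrics on the projective plane. As far as we know, the question has
remained open for the sphere, even for reversible metrics. We answer it for
Finsler metrics on the sphere, reversible or not. Let ${\cal G}$ be the
group $\Diff(M)\times\Z/2$, whose second factor acts on metrics by the
reversal $\overline F(v)=F(-v)$. In section~\ref{space} we prove

\medskip
\noindent{\bf Retraction Theorem} (Theorem \ref{retraction}) {\em There is
a ${\cal G}$-equivariant strong deformation retraction of $\Zoll(M)$ onto
$\Round(M)$.}
\medskip

\noindent Because of the equivariance, a metric keeps all of its
symmetries while it is being deformed. This gives the following.

\medskip
\noindent{\bf Contractibility Theorem} (Corollary \ref{contractible}) {\em
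The space $\Zoll(M)$ is contractible, and so is its subspace of reversible
metrics. More generally, the Zoll metrics invariant under any given compact
subgroup of ${\cal G}$ form a contractible space.}
\medskip

\noindent In particular, any two Riemannian Zoll metrics on $M$ are joined
by a path of reversible Zoll Finsler metrics. Taking the subgroup generated
by the antipodal map, we recover the contractibility proven in
\cite{Sabourau} and extend it to irreversible metrics.

Let $Z$ be the bundle of tangent rays of $M$. A Zoll metric gives $Z$ a
second circle fibering, by the orbits of the geodesic flow. The base of
this fibering is a 2-sphere with a natural area form. The geodesics passing
through a point $x$ of $M$ make up a closed curve in the base, the {\it
dual curve} of $x$. The main step in the proof is to determine which
families of curves occur in this way.

\medskip
\noindent{\bf Realization Theorem} (Proposition \ref{dual} and Theorem
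\ref{realize}) {\em A smooth family of simple closed curves in the unit
sphere, parameterized by $M$, is the family of dual curves of a Zoll metric
if and only if each curve bisects the area and, for each nonzero tangent
vector of $M$, the corresponding normal variation has exactly two zeros,
both simple.}
\medskip

Each Zoll geodesic flow on the sphere is known to be conjugate to the round
one by a diffeomorphism that matches the contact forms \cite{ABHS1,ABHS2}.
As an application, we show that the conjugacies can be chosen for all
metrics at once. Here $\lambda_F$ is the Hilbert contact form of $F$
on~$Z$.

\medskip
\noindent{\bf Parameterized Conjugacy Theorem} (Corollary
\ref{conjugacy}) {\em Fix a round metric $F_*$. There is a continuous map
$F\mapsto\Phi_F$ from $\Zoll(M)$ to $\Diff(Z)$ such that
$\Phi_F^*\lambda_F=\lambda_{F_*}$ for every~$F$.}
\medskip

We mention two things that are not proven here. Our deformation need not
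keep a Riemannian metric Riemannian, so it does not decide whether the
Riemannian Zoll metrics form a connected space by themselves. Also, we do
not treat irreversible metrics whose geodesics are closed but not simple.
For reversible metrics, simplicity is no restriction (see the end of
section~\ref{space}).

The closest earlier work is \cite{Sabourau}, and we take from it the idea
of applying the curve shortening flow to a whole family of curves while
counting zeros to keep the family nondegenerate. There the flow is applied
to the geodesics themselves, and a metric is recovered from the Crofton
formula of J.~C.~\'Alvarez Paiva and G.~Berck \cite{AB}. This requires the
geodesics to bisect the round sphere. They do so when the metric comes from
the projective plane, but in general they do not, and the flow then shrinks
them to points. Our first new step is to shorten the dual curves instead,
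since these always bisect area. The duality itself is classical in path
geometry (see for example \cite{Bryant}). The second new step is the
integral formula~(\ref{formula}), which replaces the Crofton formula and
needs no reversibility. It can be viewed as solving the Legendrian curve
shortening flow of K.~Smoczyk \cite{Smoczyk} from infinite time. Other
deformation theorems for spaces of circle fiberings appear in
\cite{GW,Fang}.

To work on the dual sphere, which changes with the metric, we follow
J.~Kalliongis and D.~McCullough \cite{KM}. They combined the local
cross-sections of R.~Palais \cite{Palais} with an {\it aligned} exponential
map that respects a fibering, and used the resulting fibration theorems to
study the space of all fiberings of a manifold. We regard $\Zoll(M)$ as a
space of fiberings of $Z$. In section~\ref{aligned} the aligned exponential
provides local cross-sections for it, and these identify the dual spheres
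of nearby metrics. Section~\ref{forms} contains preliminaries on Finsler
metrics. In section~\ref{dualsphere} we give the dual sphere a canonical
round metric. The dual curves are shortened in section~\ref{shorten}, and
in section~\ref{recover} we recover a Zoll metric at each time. The main
results are assembled in section~\ref{space}.

All spaces of maps, forms and metrics carry the $C^\infty$-topology. A
Finsler metric is a function $F\colon TM\to[0,\infty)$ which is positively
homogeneous of degree~1, is smooth and positive off the zero section, and
has the property that the fiberwise Hessian of $F^2$ is positive definite
there. We write $\Sph$ for the unit sphere in $\R^3$ and $\omega$ for its
area form. It is kept distinct from $M$.

\section{Finsler metrics and semibasic forms}
\label{forms}

Let $\pi\colon Z\to M$ be the projection and put $Z_x=\pi^{-1}(x)$. We
orient these circles using a fixed orientation of $M$. Recall that $Z$ is
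diffeomorphic to $\R P^3$.

A 1-form $\lambda$ on $Z$ is {\it semibasic} if it vanishes on vectors
tangent to the circles $Z_x$. For $v\in T_xM$, let $\lambda[v]\colon
Z_x\to\R$ be the function obtained by evaluating $\lambda$ on any lift
$\widetilde v$ of $v$. If $V$ is tangent to $Z_x$, then
\begin{equation}
d\lambda(V,\widetilde v)=V(\lambda[v])\ .
\label{dlambda}
\end{equation}
To see this, extend $V$ to a field tangent to the fibers, and extend
$\widetilde v$ to a field that projects to a field on $M$. Their bracket is
tangent to the fibers, so two of the three terms in the usual formula for
$d\lambda$ vanish.

We call a semibasic form $\lambda$ {\it convex} if for every nonzero $v\in
TM$,
\begin{enumerate}
\item[(a)] $\lambda[v]$ has exactly two critical points, both
nondegenerate, and
\item[(b)] $\lambda[v]$ takes both positive and negative values.
\end{enumerate}

The {\it Hilbert form} $\lambda_F$ of a Finsler metric $F$ is the semibasic
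form whose value at the ray through $u$ is the fiber derivative of $F$ at
$u$. It is a contact form, and its Reeb flow is the unit speed geodesic
flow. On each $Z_x$ it parameterizes the unit circle of the dual norm.
Therefore it is convex, and $F(v)=\max\lambda_F[v]$. The converse is also
true.

\begin{lemma}\label{recognize}
If $\lambda$ is convex, then $F(v)=\max\lambda[v]$ is a Finsler metric
which depends continuously on $\lambda$. Moreover
$\lambda=\phi^*\lambda_F$ for a diffeomorphism $\phi$ of $Z$ that preserves
each~$Z_x$.
\end{lemma}

\begin{pf}{recognize}
Regard $\lambda$ as giving a closed curve $c\colon Z_x\to T_x^*M$. By~(a),
no nonzero $v$ annihilates both $c'$ and $c''$ at a point, so $c$ is
immersed with nowhere zero curvature. By~(a) again, each unoriented tangent
direction occurs exactly twice, so the tangent turns through $\pm2\pi$.
Thus $c$ is an imbedding and bounds a convex body with positively curved
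boundary. By~(b) the origin is interior to this body. Its support function
$F$ is therefore a Finsler metric.

Let $\phi(z)$ be the ray of vectors $u$ for which $\lambda[u]$ has its
maximum at $z$. This is the Gauss map of $c$, so $\phi$ is a
diffeomorphism, and it depends continuously on $\lambda$. We have
$F(u)=\lambda[u](\phi^{-1}[u])$, which shows that $F$ depends continuously
on $\lambda$. Since $\phi^{-1}[u]$ is a critical point of $\lambda[u]$, the
fiber derivative of $F$ at $u$ is $c(\phi^{-1}[u])$. This says that
$\lambda=\phi^*\lambda_F$.
\end{pf}

\begin{lemma}\label{iszoll}
Let $\lambda$ be convex. Suppose that $d\lambda=q^*\omega$ for a smooth map
$q\colon Z\to\Sph$ which is injective on each $Z_x$. Then the metric $F$ of
lemma~\ref{recognize} is Zoll, and $q\phi^{-1}$ is an orbit map for its
geodesic flow.
\end{lemma}

\begin{pf}{iszoll}
Since $\lambda=\phi^*\lambda_F$ is a contact form, $d\lambda$ is nowhere
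zero. Hence $q$ is a submersion and its fibers are tangent to the Reeb
field. As $Z$ is compact and connected and $\Sph$ is simply connected, $q$
is a fibering with connected fibers. By Stokes' theorem $\lambda$ has the
same integral $\ell$ over every fiber. So the Reeb flow makes $Z$ a
principal $\R/\ell\Z$-bundle, with connection $\lambda$ and Euler number
$\pm4\pi/\ell$. Since $H_1(Z)=\Z/2$, the Euler number is $\pm2$ and
$\ell=2\pi$. An orbit meets each $Z_x$ at most once, so every geodesic is
simple.
\end{pf}

\section{Local cross-sections from the aligned exponential}
\label{aligned}

For $F\in\Zoll(M)$, the geodesic flow $\varphi^F$ is a free action of
$\R/2\pi\Z$ on $Z$. Let $\Gamma_F$ be its orbit space. The form
$d\lambda_F$ descends to an area form $\omega_F$ on $\Gamma_F$. This closed
oriented surface has finite fundamental group, so it is a sphere. The Euler
number of $Z\to\Gamma_F$ is $\pm2$, so the total area is~$4\pi$.

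We recall the part of the construction of \cite{KM} that we need. Let
$p\colon Z\to B$ be a fibering of closed Riemannian manifolds, and call a
vector {\it horizontal} when it is orthogonal to the fibers of $p$. For a
horizontal vector $\xi$ at $z$, the aligned exponential $\Exp_a(\xi)$ is
the endpoint of the horizontal path which starts at $z$ and covers the
geodesic $\Exp(t\,p_*\xi)$, $0\leq t\leq1$. It is smooth in $\xi$, and
\begin{equation}
p(\Exp_a(\xi))=\Exp(p_*\xi)\ .
\label{expa}
\end{equation}
The next proof combines this map with averaging, as is done for spaces of
Seifert fiberings in \cite{HKMR}. Its second half is Moser's argument,
which A.~Weinstein \cite{Weinstein} applied to paths of Zoll metrics.

\begin{theorem}\label{section}
Each $F_0\in\Zoll(M)$ has a neighborhood $U$ on which there is a continuous
map $\chi\colon U\to\Diff(Z)$ with $\chi(F_0)=1_Z$ and
$\chi(F)^*\lambda_F=\lambda_{F_0}$.
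\end{theorem}

\begin{pf}{section}
Identify $\Gamma_{F_0}$ with $\Sph$ by any diffeomorphism, and let $p\colon
Z\to\Sph$ be the orbit map. For $F$ near $F_0$, let $p_F(z)$ be the radial
projection to $\Sph$ of
$$\frac1{2\pi}\int_0^{2\pi}p(\varphi^F_t(z))\,dt\ .$$
Then $p_F$ is constant on the orbits of $\varphi^F$, it depends
continuously on $F$, and $p_{F_0}=p$. Let $\xi_F(z)$ be the horizontal
vector at $z$ which projects to the shortest vector with exponential
$p_F(z)$, and define
$$\psi_F(z)=\Exp_a(\xi_F(z))\ .$$
Since $\psi_{F_0}=1_Z$, the map $\psi_F$ is a diffeomorphism for $F$ near
$F_0$. By (\ref{expa}), $p\psi_F=p_F$. So $\psi_F$ carries each orbit of
$\varphi^F$ into, and hence onto, a fiber of $p$. For $F$ near $F_0$ it
preserves their orientations.

Put $\delta=(\psi_F^{-1})^*\lambda_F-\lambda_{F_0}$ and
$\mu_s=\lambda_{F_0}+s\delta$ for $0\leq s\leq1$. After shrinking $U$,
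these are all contact forms. The directions of the fibers of $p$ lie in the
kernel of $d\mu_s$, and $\delta$ has integral zero over each fiber. Thus
the Reeb field $R_s$ of $\mu_s$ is tangent to the fibers and has period
$2\pi$, and the function $g=-\delta(R_s)$ has mean zero on each orbit. If
$\rho_t$ is the flow of $R_s$, then
$$f_s=\frac1{2\pi}\int_0^{2\pi}t\,g\circ\rho_t\,dt$$
satisfies $R_sf_s=g$. The form $\delta+df_s$ vanishes on $R_s$, so there is
a unique field $Y_s$ in $\ker\mu_s$ with $\iota_{Y_s}d\mu_s=-\delta-df_s$.
The Lie derivative of $\mu_s$ along $f_sR_s+Y_s$ is $-\delta$. Hence the
time-one map $\theta_F$ of this time-dependent field satisfies
$\theta_F^*\mu_1=\mu_0$. Take $\chi(F)=\psi_F^{-1}\theta_F$.
\end{pf}

\section{The dual sphere}
\label{dualsphere}

We will shorten curves in $\Gamma_F$ using a round metric whose area form
is $\omega_F$. The following lemma lets us choose one naturally.

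\begin{lemma}\label{rounding}
Let $B$ be a smooth 2-sphere. To each Riemannian metric $k$ and each smooth
positive density $m$ of total mass $4\pi$ on $B$, one can assign a metric
$R(k,m)$ of curvature $1$ with area density $m$. The assignment is
continuous and commutes with diffeomorphisms. If $k$ has curvature $1$ and
area density $m$, then $R(k,m)=k$.
\end{lemma}

\begin{pf}{rounding}
There is a conformal diffeomorphism $c\colon(B,k)\to\Sph$, and when
normalized at three points it depends continuously on $k$ \cite{EE}. By
\cite{DE}, we may compose it with a M\"obius transformation so that $c_*m$
has its center of mass at the origin. This transformation is unique up to
${\rm O}(3)$ and, modulo ${\rm O}(3)$, depends continuously on the measure.
So the pullback $k'$ of the metric of $\Sph$ is determined by $(k,m)$, and
is continuous in it.

Write $m=\rho\,dA$, where $dA$ is the area density of $k'$, and solve
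$\Delta f=1-\rho$ with respect to $k'$. The flow $\theta_s$ of the
time-dependent field $\nabla f/(1-s+s\rho)$ satisfies
$\theta_s^*((1-s+s\rho)\,dA)=dA$. Put $R(k,m)=(\theta_1)_*k'$. In the
situation of the last sentence of the lemma, $k'=k$ and $\theta_1$ is the
identity.
\end{pf}

Let $\Q$ be the space of smooth maps $q\colon Z\to\Sph$ which restrict on
each $Z_x$ to an imbedding whose image bounds two disks of area $2\pi$. For
$q\in\Q$, let $s$ be arclength along these curves, $T=\partial_sq$ the unit
tangent, $N=q\times T$ the unit normal, and
$\kappa=\langle\partial_sT,N\rangle$ the geodesic curvature. Define 1-forms
on $Z$ by
$$\sigma=\langle dq,T\rangle\ ,\qquad\nu=\langle dq,N\rangle\ ,\qquad
\alpha=\langle dT,N\rangle\ .$$
Then $dq=\sigma T+\nu N$, $dT=-\sigma q+\alpha N$ and $dN=-\nu q-\alpha T$.
These give the structure equations
\begin{equation}
q^*\omega=\sigma\wedge\nu\ ,\qquad d\nu=\sigma\wedge\alpha\ ,\qquad
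d\alpha=-q^*\omega\ .
\label{structure}
\end{equation}
On $\partial_s$, the forms $\sigma$, $\nu$ and $\alpha$ take the values
$1$, $0$ and $\kappa$. So $\nu$ is semibasic, and $\nu[v]$ is the normal
variation of the curve $q(Z_x)$ when $x$ moves in the direction $v$. From
(\ref{dlambda}) and (\ref{structure}) we see that for any semibasic form
$\lambda$,
\begin{equation}
d\lambda=q^*\omega\quad\hbox{implies}\quad\partial_s\lambda[v]=\nu[v]\ .
\label{primitive}
\end{equation}
We call $q\in\Q$ a {\it Sturm family} if for every nonzero $v\in TM$, the
function $\nu[v]$ has exactly two zeros, both simple.

A diffeomorphism $f$ of $M$ induces a diffeomorphism $\widehat f$ of $Z$.
Let $r\colon Z\to Z$ send each ray to its opposite. Then
$\lambda_{f^*F}=\widehat f^{\,*}\lambda_F$ and $\lambda_{\overline
F}=-r^*\lambda_F$.

\begin{proposition}\label{dual}
Each $F\in\Zoll(M)$ determines a Sturm family $q_F$, up to composition with
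elements of ${\rm SO}(3)$, which is an orbit map for the geodesic flow and
satisfies $q_F^*\omega=d\lambda_F$. Moreover:
\begin{enumerate}
\item[\rm(i)] Near any metric, $q_F$ can be chosen to depend continuously
on~$F$.
\item[\rm(ii)] Up to ${\rm SO}(3)$, $q_{f^*F}=q_F\widehat f$ and
$q_{\overline F}=-q_Fr$.
\item[\rm(iii)] If $F$ is round, then each $q_F(Z_x)$ is a great circle.
\end{enumerate}
\end{proposition}

\begin{pf}{dual}
A tangent vector $\xi$ to $\Gamma_F$ at a geodesic $\gamma$ lifts uniquely
to a field in $\ker\lambda_F$ along the corresponding orbit. The projection
of this field to $M$ is a Jacobi field $J$ along $\gamma$, and $J$ vanishes
identically only if $\xi=0$. Define a Riemannian metric on $\Gamma_F$ by
$$k_F(\xi,\xi)=\int_0^{2\pi}g_{\gamma'(t)}(J(t),J(t))\,dt\ ,$$
where $g_u$ is the fiberwise Hessian of $F^2/2$ at $u$. Give $\Gamma_F$ the
round metric $R(k_F,|\omega_F|)$. Let $q_F$ be the orbit map followed by an
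isometry $\Gamma_F\to\Sph$ that pulls $\omega$ back to $\omega_F$. Such an
isometry is unique up to ${\rm SO}(3)$. Statement~(ii) holds because every
step is natural, the sign arising because reversal negates the area form.

For~(i), the diffeomorphisms $\chi(F)$ of theorem~\ref{section} identify
$(\Gamma_F,\omega_F)$ with $(\Gamma_{F_0},\omega_{F_0})$ for all $F$ near
$F_0$. Under this identification $k_F$ is continuous in $F$, and therefore
so is the round metric. The isometry to $\Sph$ is continuous in $F$ once we
normalize it at one point and one direction.

The geodesic flow is nowhere tangent to $Z_x$, so $q_F$ immerses $Z_x$. It
is injective on $Z_x$ because the geodesics are simple. Let $D$ be a disk
bounded by $q_F(Z_x)$, and let $e$ be a section of $q_F$ over $D$. Over
$\partial D$, the section $e$ differs from the section $Z_x$ by a map to
$\R/2\pi\Z$, and $\lambda_F$ vanishes along $Z_x$. Therefore
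$$\int_D\omega=\int_{\partial D}e^*\lambda_F\in2\pi\Z\ .$$
This area lies strictly between $0$ and $4\pi$, so it is $2\pi$. Thus
$q_F\in\Q$. It is a Sturm family by (\ref{primitive}) and the convexity
of~$\lambda_F$.

If $F$ is round, the rotations of $M$ about $x$ act on $\Gamma_F$ by
isometries, and act transitively on the dual curve of $x$. So this curve
has constant geodesic curvature. Since it bisects the area, it is a great
circle.
\end{pf}

\section{Shortening the dual curves}
\label{shorten}

Starting from $q\in\Q$, we move all of the curves simultaneously by the
curve shortening flow
\begin{equation}
\partial_tq_t=\kappa N\ ,\qquad q_0=q\ .
\label{csf}
\end{equation}
We use the theorem of M.~Grayson \cite{Grayson}: under this flow a simple
closed curve in a closed Riemannian surface remains simple, and either it
shrinks to a point in finite time, or it exists for all time and its
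curvature tends to zero together with all derivatives. Convergence of a
single bisecting curve in $\Sph$ to a great circle is due to M.~Gage
\cite{Gage} together with \cite{Grayson}. We need convergence together with
all derivatives in $x$, so we give the argument. It is an instance of the
principle of linearized stability for a manifold of equilibria \cite{PSZ}.

\begin{proposition}\label{converge}
For $q\in\Q$, the solution $q_t$ exists for all $t\geq0$ and lies in $\Q$.
The map $(q,t)\mapsto q_t$ extends to a continuous map
$\Q\times[0,\infty]\to\Q$, and each $q_\infty(Z_x)$ is a great circle.
\end{proposition}

\begin{pf}{converge}
By the Gauss--Bonnet theorem, the area $A$ on the side of a curve to which
$N$ points satisfies $A'=-\int\kappa\,ds=A-2\pi$. So $A$ remains equal to
$2\pi$, no curve shrinks to a point, and the flow exists for all time. For
finite $t$, the usual smooth dependence of solutions on their initial data
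shows that $q_t$ is smooth on $Z$ and is continuous in $(q,t)$. The length
of each curve is bounded above and away from zero, and its curvature tends
to zero. So along a sequence of times it converges smoothly to a great
circle, which is traversed only once because the curve is simple.

We next study the flow near a great circle, which we take as the equator.
Use the longitude $\theta$ and the height $z$ as coordinates, so that the
metric is $(1-z^2)\,d\theta^2+dz^2/(1-z^2)$ and $\omega=d\theta\wedge dz$.
A graph $z(\theta)$ bisects the area exactly when $z$ has mean zero. It
makes the angle $\vartheta=\arctan(z_\theta/(1-z^2))$ with the parallels,
and $\kappa\,ds=d\vartheta+z\,d\theta$. If the graph moves with normal
speed $\kappa$, then $z_t\,d\theta=\kappa\,ds$. So up to parameterization,
(\ref{csf}) becomes
\begin{equation}
z_t=P(z)\ ,\qquad P(z)=\partial_\theta\arctan\Big(\frac{z_\theta}{1-z^2}
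\Big)+z\ .
\label{graph}
\end{equation}
The great circles near the equator are the graphs of the functions
$g_a=u/\sqrt{1+u^2}$, where $u=a_1\cos\theta+a_2\sin\theta$ and $a\in\R^2$
is small. They satisfy $P(g_a)=0$.

Fix $k\geq8$, and let $E_j$ be the space of functions of mean zero in the
Sobolev space $H^j(S^1)$. Define Hilbert spaces of functions of
$t\in[0,\infty)$ by
$$\begin{aligned}
{\cal X}&=\{\,y\mid e^ty\in L^2(E_{k+1})\hbox{ and }e^ty_t\in
L^2(E_{k-1})\,\}\ ,\\
{\cal Y}&=\{\,f\mid e^tf\in L^2(E_{k-1})\,\}\ .
\end{aligned}$$
For $y\in{\cal X}$, the function $e^ty$ is continuous and bounded with
values in $E_k$, by a constant times the norm of $y$. Near the origin of
$\R^2\times{\cal X}$, define a map to ${\cal Y}\times E_k$ by
$$\Psi(a,y)=\big(\,y_t-P(g_a+y),\ g_a+y(0)\,\big)\ .$$
Since $P(g_a)=0$, we can write
$P(g_a+y)=b_2y_{\theta\theta}+b_1y_\theta+b_0y$, where the $b_i$ are smooth
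functions of $(a,\theta,y,y_\theta)$. These coefficients depend smoothly on
$(a,y)$ as elements of the Banach algebra of bounded continuous maps
$[0,\infty)\to H^{k-1}(S^1)$. Therefore $\Psi$ is smooth. Its derivative at
the origin is
$$(a,y)\mapsto\big(\,y_t-y_{\theta\theta}-y,\
a_1\cos\theta+a_2\sin\theta+y(0)\,\big)\ .$$
This is an isomorphism, as we see one Fourier mode at a time. On the modes
$|j|\geq2$ the equation is $y_t+(j^2-1)y=f$ with $j^2-1\geq3$, and we solve
forward from the given initial value. On the modes $|j|=1$ the only
solution in ${\cal X}$ is $y=-\int_t^\infty f$, and $a$ is then determined
by the initial value.

By the inverse function theorem, there is a neighborhood $W$ of $0$ in
$E_k$ such that the solution of (\ref{graph}) with initial value in $W$ has
the form
\begin{equation}
z(t)=g_a+y(t)\ ,
\label{decay}
\end{equation}
where $(a,y)\in\R^2\times{\cal X}$ is a smooth function of the initial
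value.

Now fix $q^0\in\Q$ and $x_0\in M$. At some finite time the curve over $x_0$
is the graph, over a suitable great circle, of a function in $W$. The same
is then true for all $(q,x)$ near $(q^0,x_0)$. By (\ref{decay}), the
derivatives of $z-g_a$ and of $z_t=P(g_a+y)$ with respect to $(x,\theta)$,
up to order $k-3$, are $O(e^{-t})$, uniformly for $(q,x)$ near $(q^0,x_0)$.

It remains to account for the parameterization. The velocity in (\ref{csf})
is normal to the curve, so the longitude $\Theta$ of the image of a point
of $Z$ satisfies the ordinary differential equation
$$\Theta_t=-\frac{z_tz_\theta}{(1-z^2)^2+z_\theta^2}\ ,$$
with the right side evaluated at $(x,\Theta,t)$. The right side is
$O(e^{-t})$ with its derivatives up to order $k-3$. By Gronwall's
inequality, $\Theta$ converges in $C^{k-4}$ as $t\to\infty$, and its
derivative along $Z_x$ stays bounded away from zero. Thus $q_t$ converges
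in $C^{k-4}$ near $Z_{x_0}$, uniformly for $q$ near $q^0$, and the limit
imbeds each fiber as a great circle. Since $M$ is compact and $k$ was
arbitrary, the proposition follows.
\end{pf}

We must also know that the family does not degenerate in the limit. For
this we use a coefficient estimate of the kind found by M.~Robertson
\cite{Robertson}. Write $\widehat w(j)$ for the Fourier coefficients of a
function $w$ on the circle.

\begin{lemma}\label{fourier}
Let $w$ be a continuous real function of mean zero on the circle, which is
nonnegative on an arc and nonpositive on the complementary arc. Then
$|\widehat w(j)|\leq j^2|\widehat w(1)|$ for all~$j$.
\end{lemma}

\begin{pf}{fourier}
After a rotation, the first arc is $[-\delta,\delta]$ with $0<\delta<\pi$.
The function $m=(\cos\theta-\cos\delta)\,w$ is nonnegative, so $|\widehat
m(j)|\leq\widehat m(0)\leq|\widehat w(1)|$. We have $\widehat w(0)=0$ and
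$$\widehat w(j+1)-2\cos\delta\;\widehat w(j)+\widehat w(j-1)=2\widehat
m(j)\ .$$
Put $U_j=\sin j\delta/\sin\delta$, so that $|U_j|\leq j$ for $j\geq 1$.
Solving the recurrence gives
$$\widehat w(j)=U_j\widehat w(1)+2\sum_{i=1}^{j-1}U_{j-i}\,\widehat m(i)\
,$$
which has modulus at most $(j+j(j-1))|\widehat w(1)|$. For negative $j$,
take complex conjugates.
\end{pf}

\begin{lemma}\label{limit}
Let $q\in\Q$ and $v\in T_xM$. Suppose that at every finite time, $\nu[v]$
has exactly two zeros, both simple. Then $\nu[v]$ is not identically zero
at $t=\infty$.
\end{lemma}

\begin{pf}{limit}
Take $q_\infty(Z_x)$ as the equator, and use the notation of the previous
proof for large $t$. For the curve over $x$ we have $a=0$, so $z=O(e^{-t})$
in $C^7$. Let $w$ be the derivative of $z$ in the direction $v$. Evaluating
$q^*\omega$ on $\partial_s$ and a lift of $v$ gives
$\nu[v]=w\,\partial_s\Theta$. So $w$ has exactly two zeros, both simple. It
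has mean zero because all of the curves bisect the area.

Differentiating (\ref{graph}), we find that
$$w_t=w_{\theta\theta}+w+\partial_\theta(c_1w_\theta+c_0w)\ ,$$
where $c_0$ and $c_1$ are $O(e^{-t})$ in $C^6$. Multiply by
$\varepsilon=e^{-i\theta}/2\pi$ and integrate by parts. The first two terms
cancel, leaving
$$\frac d{dt}\widehat w(1)=\int w\,G\,d\theta\ ,\qquad
G=(c_1\varepsilon_\theta)_\theta-c_0\varepsilon_\theta\ .$$
Since $G=O(e^{-t})$ in $C^4$, we have $|\widehat G(j)|\leq Ce^{-t}j^{-4}$
for $j\neq0$. Parseval's identity and lemma~\ref{fourier} now give
$$\Big|\frac d{dt}\widehat w(1)\Big|\leq C'e^{-t}\,|\widehat w(1)|\ .$$
Lemma~\ref{fourier} also shows that $\widehat w(1)\neq0$ at finite times.
As $e^{-t}$ is integrable, the limit of $\widehat w(1)$ is nonzero.
\end{pf}

\section{Recovering the metric}
\label{recover}

For $q\in\Q$ put
$$\beta(q)=\kappa\sigma-\alpha\ .$$
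This form vanishes on $\partial_s$, so it is semibasic. Applying
(\ref{dlambda}) to $\nu$ and using $d\nu=\sigma\wedge\alpha$, we obtain
\begin{equation}
\beta(q)[v]=-\partial_s\nu[v]\ .
\label{beta}
\end{equation}
Reversing the orientation of the fibers changes the signs of $\kappa$ and
$\sigma$ but not that of $\alpha$. Consequently, if $\phi$ is any
diffeomorphism of $Z$ that permutes the circles $Z_x$, and $A\in{\rm
O}(3)$, then
\begin{equation}
\beta(Aq\phi)=(\det A)\,\phi^*\beta(q)\ .
\label{natural}
\end{equation}
For $0\leq t\leq\infty$, define a semibasic form by
\begin{equation}
\lambda_t=\int_0^\infty e^{-\tau}\beta(q_{t+\tau})\,d\tau\ .
\label{formula}
\end{equation}
By proposition~\ref{converge}, it depends continuously on
$(q,t)\in\Q\times[0,\infty]$, and $\lambda_\infty=\beta(q_\infty)$.

\begin{lemma}\label{heat}
For $0\leq t\leq\infty$ we have $d\lambda_t=q_t^*\omega$. For each $v\in
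TM$, the functions $h=\lambda_t[v]$ and $n=\nu[v]$ satisfy $h_s=n$. At
finite times
$$h_t=h_{ss}+h\qquad\hbox{and}\qquad n_t=n_{ss}+(1+\kappa^2)\,n\ ,$$
while $h_{ss}+h=0$ at $t=\infty$.
\end{lemma}

\begin{pf}{heat}
Put $\Omega_t=q_t^*\omega$. Since $\omega(\kappa N,dq)=-\kappa\sigma$,
Cartan's formula gives $\partial_t\Omega_t=-d(\kappa\sigma)$. Together with
(\ref{structure}), this shows that
$d\beta(q_t)=\Omega_t-\partial_t\Omega_t$. So for finite $t$,
$$d\lambda_t=-\int_0^\infty\partial_\tau\big(e^{-\tau}\Omega_{t+\tau}\big)
\,d\tau=\Omega_t\ ,$$
and the case $t=\infty$ follows by continuity. Now $h_s=n$ by
(\ref{primitive}), and then $\beta(q_t)[v]=-h_{ss}$ by (\ref{beta}).

From (\ref{formula}) we have $\partial_t\lambda_t=\lambda_t-\beta(q_t)$,
which is the equation for $h$. The equation at $t=\infty$ is the identity
$\lambda_\infty=\beta(q_\infty)$. The equation for $n$ follows from that
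for $h$ and the relation
$\partial_t\partial_s=\partial_s\partial_t+\kappa^2\partial_s$, which holds
under the curve shortening flow.
\end{pf}

We will use S.~Angenent's form of Sturm's theorem \cite{Angenent}. It
concerns a solution of $u_t=au_{\theta\theta}+bu_\theta+cu$ on the circle,
with smooth coefficients and $a>0$, whose initial value is not identically
zero. At each positive time the number of zeros of $u$ is finite. This
number is nonincreasing in $t$, and it drops strictly across any time at
which $u$ has a multiple zero.

\begin{theorem}\label{realize}
Let $q$ be a Sturm family. For $0\leq t\leq\infty$, $q_t$ is a Sturm family
and $\lambda_t$ is convex. The formula
$$F(q,t)(v)=\max\lambda_t[v]$$
defines a Zoll metric, depending continuously on $(q,t)$, whose dual curves
are the curves of $q_t$. The metric $F(q,\infty)$ is round.
\end{theorem}

\begin{pf}{realize}
Fix $v\neq0$, and let $h$ and $n$ be as in lemma~\ref{heat}. For small $t$,
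$n$ has exactly two zeros. At every time it has at least two, since it is
the derivative of the function $h$ on a circle. By Sturm's theorem the
number of zeros is always two, and they are always simple.

At $t=\infty$, lemma~\ref{limit} shows that $h$ is not identically zero. It
satisfies $h_{ss}+h=0$ on a circle of length $2\pi$, so it is a nonzero
combination of $\cos s$ and $\sin s$. Thus $q_t$ is a Sturm family for all
$t\in[0,\infty]$, and $\lambda_t$ satisfies condition~(a) for convexity.

For condition~(b), suppose that $h\geq0$ everywhere at some finite time. By
the maximum principle for the equation $h_t=h_{ss}+h$, the same holds at
all later times, and hence at $t=\infty$. But there $h$ takes both signs.
The case $h\leq0$ is excluded in the same way. So $\lambda_t$ is convex,
and lemmas~\ref{recognize} and~\ref{iszoll} give the assertions
about~$F(q,t)$.

At $t=\infty$ the normal $N$ is constant along each great circle, so it
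defines a smooth map $\overline N\colon M\to\Sph$. Since $\kappa=0$, we
have $\lambda_\infty=-\alpha=\langle T,dN\rangle$. As we go around $Z_x$,
the vector $T$ runs through all unit vectors tangent to $\Sph$ at
$\overline N(x)$. Therefore $F(q,\infty)(v)=|d\overline N(v)|$. This is
positive for $v\neq0$, so $\overline N$ is a local diffeomorphism and
$F(q,\infty)$ is a Riemannian metric of curvature~1.
\end{pf}

\section{The space of Zoll metrics on the 2-sphere}
\label{space}

We can now prove the main result.

\begin{theorem}\label{retraction}
There is a ${\cal G}$-equivariant strong deformation retraction of
$\Zoll(M)$ onto $\Round(M)$.
\end{theorem}

\begin{pf}{retraction}
For $F\in\Zoll(M)$ and $0\leq t\leq\infty$, put $F^t=F(q_F,t)$, where $q_F$
is given by proposition~\ref{dual}. The curve shortening flow commutes with
${\rm O}(3)$ and with diffeomorphisms of $Z$ that permute the circles
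$Z_x$. So by (\ref{natural}), $F^t$ does not depend on the choice of $q_F$.
By proposition~\ref{dual}(i) and theorem~\ref{realize}, it is a Zoll metric
which is continuous in $(F,t)$, and $F^\infty$ is round.

By proposition~\ref{dual}(ii) and (\ref{natural}), replacing $F$ by $f^*F$
replaces $\lambda_t$ by $\widehat f^{\,*}\lambda_t$, and so replaces $F^t$
by $f^*F^t$. Replacing $F$ by $\overline F$ replaces $\lambda_t$ by
$-r^*\lambda_t$. Since $\max(-\lambda_t[v])=\max\lambda_t[-v]$, this
replaces $F^t$ by its reversal. Thus $F\mapsto F^t$ is ${\cal
G}$-equivariant.

It remains to join $F$ to $F^0$. The forms $\lambda_F$ and $\lambda_0$ are
semibasic, and both have exterior derivative $q_F^*\omega$. Since
$H^1(Z;\R)=0$, their difference is the differential of a function, which
must be constant on each $Z_x$. So $\lambda_0=\lambda_F+\pi^*du$ for a
function $u$ on $M$, and $F^0=F+du$. For $0\leq c\leq1$, the form
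$\lambda_F+c\,\pi^*du$ satisfies condition~(a), because we have only added
a constant to each function $\lambda_F[v]$. Its maximum in the direction
$v$ is $(1-c)F(v)+cF^0(v)$, which is positive for all $v\neq0$. Applying
this to both $v$ and $-v$ gives condition~(b). By lemma~\ref{iszoll}, the
metrics $(1-c)F+cF^0$ are Zoll.

Our deformation runs along this segment and then along the path $F^t$,
$0\leq t\leq\infty$. It is continuous and equivariant. If $F$ is round,
then by proposition~\ref{dual}(iii) the flow of $q_F$ is stationary, so
$F^t=F^\infty$ for all $t$. Then $du=F^\infty-F$ is both an odd and an even
function on $TM$, so it is zero. Thus the deformation fixes $\Round(M)$.
\end{pf}

\begin{corollary}\label{contractible}
For every compact subgroup $H$ of ${\cal G}$, the space of $H$-invariant
Zoll metrics on $M$ is contractible. In particular, each of the following
is contractible:
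\begin{enumerate}
\item[\rm(i)] $\Zoll(M)$,
\item[\rm(ii)] the space of reversible Zoll metrics on $M$, and
\item[\rm(iii)] the space of Finsler metrics on the projective plane whose
lifts to $M$ are Zoll, as well as its subspace of reversible metrics.
\end{enumerate}
\end{corollary}

\begin{pf}{contractible}
By theorem~\ref{retraction}, the space in question deformation retracts to
the space of $H$-invariant round metrics. The $H$-invariant Riemannian
metrics form a convex set, which is nonempty since $H$ is compact. For such
a metric $k$, let $m_k$ be its area density rescaled to have mass $4\pi$.
By lemma~\ref{rounding}, $k\mapsto R(k,m_k)$ is a retraction of this convex
set onto the $H$-invariant round metrics, so these form a contractible
space. For the special cases, let $H$ be generated by neither, one or both
of the reversal and the antipodal map.
\end{pf}

Finally, we return to the local cross-sections of section~\ref{aligned} and
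make them global.

\begin{corollary}\label{conjugacy}
Fix $F_*\in\Round(M)$. There is a continuous map $F\mapsto\Phi_F$ from
$\Zoll(M)$ to $\Diff(Z)$ with $\Phi_F^*\lambda_F=\lambda_{F_*}$. In
particular, $\Phi_F$ conjugates the geodesic flow of $F_*$ to that of~$F$.
\end{corollary}

\begin{pf}{conjugacy}
Let ${\cal E}$ be the space of pairs $(F,\Phi)$ with
$\Phi^*\lambda_F=\lambda_{F_*}$. As in \cite{Palais,KM}, local
cross-sections give local product structures: in the notation of
theorem~\ref{section}, $(F,\Phi)\mapsto(F,\chi(F)^{-1}\Phi)$ identifies the
part of ${\cal E}$ over $U$ with the product of $U$ and the fiber over
$F_0$. The fiber over $F_*$ is nonempty and $\Zoll(M)$ is connected, so
every fiber is nonempty. Thus ${\cal E}\to\Zoll(M)$ is a principal bundle
for the group of diffeomorphisms preserving $\lambda_{F_*}$. Its base is
metrizable and contractible, so it has a section.
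\end{pf}

We close with the remark on simplicity promised in the introduction.
Suppose that $F$ is reversible and that all of its geodesics are closed. By
\cite{FLS} they have the same length, and by \cite{DMMS} at least one of
them is simple. A geodesic of a reversible metric can meet itself only
transversely, so the simple geodesics form an open and closed subset of the
connected space of all geodesics. Hence a constant multiple of $F$ is Zoll.
Corollary~\ref{contractible} therefore shows that the reversible Finsler
metrics on the 2-sphere with all geodesics closed, normalized so that the
common length is $2\pi$, form a contractible space.

\end{document}
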